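# Deligne's conjecture for Artin twists of holomorphic modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a non-CM newform of weight $k\ge 3$ and let $\rho$ be any Artin representation of $G_{\mathbf Q}$. We prove Deligne's conjecture for the non-central critical values of $L(s,f\otimes\rho)$, and for the central value when $\rho$ is monomial. We also obtain results for elliptic curves and for odd symmetric powers. The proof passes through base change to number fields of arbitrary signature, which we deduce from the totally real case.

**Contents.** 1. Introduction. 2. Preliminaries. 3. A summation formula. 4. Crossing a wall at the real place. 5. Existence of base change. 6. Proof of the main theorems.

## 1. Introduction

Let $f$ be a newform of weight $k\ge2$ and level $N$, without CM. For an Artin representation $\rho$ of $G_{\mathbf Q}$ of dimension $d$, let $d^\pm$ be the multiplicity of the eigenvalue $\pm1$ of complex conjugation. Call a quantity $A(f,\rho)$ *equivariant* if $\sigma(A(f,\rho))=A(f^\sigma,\rho^\sigma)$ for all $\sigma\in\operatorname{Aut}(\mathbf C)$. It then lies in $\mathbf Q(f,\rho)$. Shimura [Sh] found periods $u^\pm(f)$ such that
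$$A(m,f,\rho)=\frac{L(m,f\otimes\rho)}{(2\pi i)^{md}\,g(\det\rho)\,u^{\epsilon}(f)^{d^+}u^{-\epsilon}(f)^{d^-}},\qquad \epsilon=(-1)^m,\quad 1\le m\le k-1,$$
is equivariant when $d=1$. Here $g$ denotes the Gauss sum. Deligne's conjecture [D79] for the motive $M(f)\otimes\rho$ asserts the same for every $\rho$. Our main result is the following.

**Theorem 1.1.** *Suppose that $k\ge3$, and let $\rho$ be any Artin representation of $G_{\mathbf Q}$. Then $L(s,f\otimes\rho)$ has meromorphic continuation to $\mathbf C$. Let $1\le m\le k-1$, and suppose either that $m\neq k/2$ or that $\rho$ is a sum of monomial representations. Then $L(s,f\otimes\rho)$ is holomorphic at $m$ and $A(m,f,\rho)$ is equivariant.*

For odd $k$ this is the whole of Deligne's conjecture for the Artin twists of $f$. For all $k\geq 3$ it covers every critical value of $f$ over every number field, twisted by any character of finite order. We do not treat central values for general non-monomial $\rho$. In weight 2, where the only critical point is central, we obtain a more limited result.

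**Theorem 1.2.** *Let $E/\mathbf Q$ be an elliptic curve without CM, with real and imaginary periods $\Omega^\pm$. Let $M/\mathbf Q$ be a finite Galois extension of signature $(r_1,r_2)$ which is totally real or contains an imaginary abelian field; for example, $M=\mathbf Q(E[n])$ with $n\ge3$. Then $L(E/M,s)$ is entire and*
$$\frac{L(E/M,1)\,|\operatorname{disc}M|^{1/2}}{(\Omega^+)^{r_1+r_2}\,|\Omega^-|^{r_2}}\in\mathbf Q,$$
*as the Birch–Swinnerton-Dyer conjecture predicts.*

The method also applies to the third, fifth and seventh symmetric powers. To the right of the centre, it reduces Deligne's conjecture for all their Artin twists to the case of two Dirichlet characters.

**Theorem 1.3.** *Let $j\in\{2,3,4\}$, let $m$ be an integer with $(j-1)(k-1)+k/2<m\le j(k-1)$, and let $\eta$ be an odd quadratic character. For every Artin representation $\rho$, the number $B(\rho)=L(m,\operatorname{Sym}^{2j-1}f\otimes\rho)/g(\det\rho)^j$ is finite and non-zero, and $B(\rho)/\big(B(1)^{d^+}B(\eta)^{d^-}\big)$ is equivariant.*

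Algebraicity statements of this kind are presupposed in non-commutative Iwasawa theory [CFKSV]. The closest earlier result is that of Bouganis and Dokchitser [BD], for elliptic curves and representations of false Tate curve extensions; see [CDLSS] for higher weight in the same towers. These works depend on soluble base change. For CM forms see [Ku]. For non-CM $f$ and general $\rho$, even the continuation of $L(s,f\otimes\rho)$ was not available in the literature, because Brauer induction leads to fields which are not soluble over any totally real field. We therefore need the following result.

**Theorem 1.4.** *Let $k\ge2$, let $\pi$ be the automorphic representation attached to $f$, and let $K$ be any number field. There is a cuspidal automorphic representation $\pi_K$ of $\mathrm{GL}_2(\mathbf A_K)$ which is the local base change of $\pi$ at each place not dividing $N$, including the infinite places. For every character $\chi$ of $G_K$ of finite order,*
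$$L\big(s-\tfrac{k-1}2,\pi_K\otimes\chi\big)=L(s,f\otimes\operatorname{Ind}_K^{\mathbf Q}\chi).$$

For totally real $K$, the base change exists and has the expected component at every place. This is due to Dieulefait [Di] and was reproved by Clozel, Newton and Thorne [CNT, Theorem 1.1]. We take their theorem as our starting point and add three ingredients.

- A summation formula which involves all étale algebras of degree $n$ at once, and which holds as soon as base change is known in degree less than $n$.
- An archimedean argument which uses this formula to pass from fields with $r-1$ complex places to fields with $r$.
- A refinement of Brauer induction, which shows that a multiplicative invariant of Artin representations depends only on $d^\pm$, provided that on the characters of each field it depends only on their signs.

The orbital integrals in §3 are twisted forms of those of Jacquet and Rallis [JR]. The induction through partial Fourier transforms is modelled on work of W. Zhang [Zh] and Beuzart-Plessis [BP]. Sums over all extensions of degree $n$ go back to Jacquet and Zagier [JZ]. Fixing one vector at the bad places is Piatetski-Shapiro's device from the converse theorem, and Lemma 5.3 is in the spirit of the removal of poles in [BK]. Brauer induction has long been used to compare periods, for example by Hida [Hi] and in [BD].

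### Notation

Characters of Galois groups have finite order and are identified with Hecke characters. Global $L$-functions do not include gamma factors.

| Symbol | Meaning |
|---|---|
| $\pi$ | The unitary cuspidal representation attached to $f$; it is tempered |
| $S$, $\mathbf Q_S$ | The set of primes dividing $2N$, and $\prod_{p\in S}\mathbf Q_p$. A superscript $S$ omits these places but keeps $\infty$ |
| $\psi$ | The standard character of $\mathbf A/\mathbf Q$ |
| $n(b)$, $n^-(b)$ | The matrices $\begin{pmatrix}1&b\\0&1\end{pmatrix}$, $\begin{pmatrix}1&0\\b&1\end{pmatrix}$ |
| $\Pi_K$ | For an étale algebra $K$ over $\mathbf Q_v$ or $\mathbf Q$, the tensor product of the local base changes of $\pi$, in its Kirillov model for $\psi\circ\operatorname{tr}$. At infinity we take smooth vectors |
| $\mathcal S(Z)$ | The Schwartz–Bruhat space of $Z$ |
| $\operatorname{Rep}(K)$ | The ring of virtual Artin representations of $G_K$ |

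## 2. Preliminaries

Let $T$ be a non-empty finite set of places of $\mathbf Q$. Let $I_T(K)\subset\operatorname{Rep}(K)$ be the subgroup generated by the elements $\operatorname{Ind}_L^K(\chi-\chi')$, where $L/K$ is finite and $\chi,\chi'$ are characters of $G_L$ with the same components at all places above $T$. These subgroups are preserved by induction. They are ideals, by Brauer's theorem and the projection formula.

**Lemma 2.1.** *If $x\in\operatorname{Rep}(\mathbf Q)$ has $d^+=d^-=0$, then $x\in I_\infty(\mathbf Q)$.*

*Proof.* Call $y\in\operatorname{Rep}(K)$ *null* if its character vanishes at 1 and at all complex conjugations in $G_K$. Elements of $I_\infty(K)$ are null. Any virtual representation of dimension 0 is an integral combination of elements $\operatorname{Ind}(\chi-1)$, by [D73, Proposition 1.5]. So if $K$ is totally imaginary, every null element lies in $I_\infty(K)$.

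We claim that the same holds for any $K$ if $y$ factors through a 2-group. We work modulo $I_\infty$.

First let $L/K$ be quadratic and let $\chi$ be a character of $G_L$. We show that $\operatorname{Ind}_L^K\chi$ is congruent to a sum of two characters. By weak approximation we may assume $\chi^2=1$. If $\operatorname{Ind}\chi$ is irreducible, its image is dihedral of order 8. It then equals $\operatorname{Ind}_{L'}^K\chi'$, where $L'$ corresponds to the cyclic subgroup of order 4. A complex conjugation in $G_{L'}$ acts by a scalar, so $\chi'$ has the same signs as the restriction of a character of $G_K$. The induction of such a restriction is a sum of two characters.

Each irreducible representation of a 2-group is induced from a character through a chain of subgroups of index 2. Hence $y$ is congruent to a combination of characters, which we may take to have order at most 2.

Suppose that $\chi,\chi'$ are quadratic and odd on disjoint non-empty sets of real places. Let $L$ be the field cut out by $\chi\chi'$. Then $\chi|_{G_L}$ is totally even, so
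$$\chi+\chi'=\operatorname{Ind}_L^K(\chi|_{G_L})\equiv\operatorname{Ind}_L^K1=1+\chi\chi'.$$
It follows that $y\equiv a+\sum_wa_w(\chi_w-1)$, where $\chi_w$ is odd exactly at the real place $w$. Since $y$ is null, all the coefficients vanish. This proves the claim.

Now let $x$ factor through $\operatorname{Gal}(M/\mathbf Q)$. A complex conjugation generates its own centralizer in $G_{\mathbf Q}$. By compactness, there is a finite Galois extension $M'\supset M$ such that every element of $\operatorname{Gal}(M'/\mathbf Q)$ commuting with a complex conjugation has order at most 2 on $M$.

Let $H\subset \operatorname{Gal}(M'/\mathbf Q)$ be nilpotent. Either its fixed field is totally imaginary, or $H$ contains a complex conjugation. In the second case the elements of odd order in $H$ commute with it, so $x|_H$ factors through a 2-group. In both cases $x|_H\in I_\infty$. Brauer's theorem gives $1=\sum_H\operatorname{Ind}_Hy_H$, so $x=\sum_H\operatorname{Ind}_H(y_H\cdot x|_H)\in I_\infty(\mathbf Q)$. ∎

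**Lemma 2.2.** *If $x\in\operatorname{Rep}(\mathbf Q)$ vanishes on the decomposition groups above $S$, then a positive multiple of $x$ lies in $I_S(\mathbf Q)$.*

*Proof.* The space $I_S(\mathbf Q)\otimes\mathbf C$ is an ideal in the ring of locally constant class functions on $G_{\mathbf Q}$. By compactness it suffices to find, for each $g$ with $x(g)\ne0$, an element of this ideal which is non-zero at $g$.

Decomposition groups of distinct places of $\overline{\mathbf Q}$ intersect trivially [NSW, Corollary 12.1.3]. So if the closed subgroup $\Gamma$ generated by $g$ met a decomposition group above $S$ non-trivially, then $g$ would belong to that group. This contradicts $x(g)\neq0$.

Choose a non-trivial character $\chi$ of $\Gamma$ and extend it to an open subgroup $U\supset\Gamma$. The union of the decomposition groups above $S$ is compact. After shrinking $U$, we can therefore assume that $\chi$ is trivial on the intersection of $U$ with this union. Then $\operatorname{Ind}_U(\chi-1)$ lies in $I_S(\mathbf Q)$, and its value at $g$ has negative real part. ∎

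For an étale $\mathbf Q$-algebra $K$ and $W\in\Pi_K$, put
$$\ell(W)=\sum_{\xi\in K^\times}W(\xi).$$
This linear form is invariant under the upper triangular subgroup of $\mathrm{GL}_2(K)$. If $W=W_\infty\otimes W_{\rm fin}$, then $W_{\rm fin}$ is bounded and supported in a fractional ideal, and $W_\infty$ is bounded and rapidly decreasing. Hence
$$|\ell(W_\infty\otimes W_{\rm fin})|\le c(W_{\rm fin})\,\nu(W_\infty)\tag{2.1}$$
for a continuous seminorm $\nu$ which is independent of $W_{\rm fin}$.

**Definition 2.3.** A *lift* of $\pi$ to a number field $K$ is a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbf A_K)$ which agrees with $\Pi_K$ at all places not above $S$. A class of number fields is *liftable* if each member has a lift, and the conductor exponents of these lifts are bounded.

By [CNT, Theorem 1.1], the totally real fields of any fixed degree form a liftable class.

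## 3. A summation formula

### 3.1. Rational functions

For a field $F$ of characteristic 0, let $\mathcal B_n(F)$ be the set of rational functions $R=Q/P$ in lowest terms, with $P$ monic of degree $n$ and $\deg Q<n$. Write $R=\sum_{j\ge0}s_jz^{-j-1}$. We use $s_0,\dots,s_{n-1}$ and the coefficients of $P$ as coordinates. Then $\mathcal B_n$ is the open subset of affine $2n$-space on which $\Delta(R)=\det(s_{i+j})_{0\le i,j<n}$ is non-zero.

If $P$ is separable, let $K_P=F[x]/(P)$. Then $R=\operatorname{tr}_{K_P/F}\big(\xi/(z-x)\big)$ for a unique $\xi\in K_P^\times$, and we write $R=(P,\xi)$.

For $\mu\ne0$, the formula
$$R=\frac{\mu}{z-a-R'}\tag{3.1}$$
gives a bijection between $\{R\in\mathcal B_n(F):s_0=\mu\}$ and the set of pairs $(R',a)\in\mathcal B_{n-1}(F)\times F$.

Let $\mathcal B_0^\circ=\mathcal B_0=\{0\}$. Inductively, let $\mathcal B_n^\circ\subset\mathcal B_n$ be the non-empty open subset where $P$ is separable, $s_0\ne0$ and $R'\in\mathcal B_{n-1}^\circ$.

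### 3.2. Local orbital integrals

Let $v\notin S$. Then $\pi_v$ is attached to a unitary character $\theta$ of $E_v^\times$, where $E_v$ is a quadratic étale $\mathbf Q_v$-algebra. For finite $v$ we take $E_v=\mathbf Q_v\times\mathbf Q_v$ and $\theta$ unramified. At infinity we take $E_v=\mathbf C$ and $\theta(z)=(z/|z|)^{k-1}$. These local data are not assumed to come from global ones.

Let $V$ be a non-degenerate Hermitian space of rank $n$ over $E_v$, and let $\mathfrak h(V)$ be its space of self-adjoint endomorphisms. Fix an isomorphism $\bigwedge^nV\cong E_v$. For $(X,y)\in\mathfrak h(V)\times V$, put
$$R_{X,y}=\langle(z-X)^{-1}y,y\rangle,\qquad\delta(X,y)=y\wedge Xy\wedge\dots\wedge X^{n-1}y.$$
Then $R_{X,y}\in\mathcal B_n$ if and only if $\delta(X,y)$ is invertible. In that case the norm of $\delta(X,y)$ is a constant multiple of $\Delta(R_{X,y})$, and $U(V)$ acts simply transitively on the pairs with the same rational function.

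For $\Phi\in\mathcal S(\mathfrak h(V)\times V)$ and $R=R_{X,y}\in\mathcal B_n(\mathbf Q_v)$, define
$$O_\Phi(R)=\theta(\delta(X,y))\int_{U(V)}\Phi(gXg^{-1},gy)\,\theta(\det g)\,dg.$$
Set $O_\Phi(R)=0$ if $R$ is not of this form.

For finite $v$ we have $U(V)=\mathrm{GL}_n(\mathbf Q_v)$, and $y$ is a pair consisting of a vector and a covector. We normalize using the standard self-dual lattice, and call the characteristic function of the integral pairs *basic*.

For a non-degenerate quadratic form $q$, let $u_q(t)$ be the operator which multiplies the Fourier transform by $\psi(-tq)$. The transform is taken with respect to the pairing $\psi(q(x+y)-q(x)-q(y))$. For an orthogonal sum, $u_q(t)$ is the tensor product of the operators for the summands. We define commuting operators on $\mathcal S(\mathfrak h(V)\times V)$ by
$$U(t)=u_{\operatorname{tr}(X^2)/2}(t),\qquad L(t)=u_{\langle y,y\rangle}(t).$$
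Thus $L(t)$ is the action of $n^-(t)$ in the Weil representation on $\mathcal S(V)$.

**Lemma 3.1.**

1. *There is a constant $A=A(n)$ such that $|O_\Phi(R)|\le\Phi^*(R)\max(1,|\Delta(R)|_v^{-1})^A$, where $\Phi^*$ is a bounded function on $\mathbf Q_v^{2n}$. It is rapidly decreasing if $v=\infty$, compactly supported if $v$ is finite, and the characteristic function of $\mathbf Z_v^{2n}$ if $\Phi$ is basic.*
2. *If $P$ is separable, the function $W_{\Phi,P}(\xi)=|\xi|^{1/2}O_\Phi(P,\xi)$ belongs to $\Pi_{K_P}$, and $W_{L(t)\Phi,P}=n^-(t)W_{\Phi,P}$. For finite $v$, every vector arises in this way. The basic function gives the normalized spherical vector when $P$ is integral with unit discriminant.*
3. *Let $\mu\neq0$ be represented by $V$. There are a Hermitian space $V'$ of rank $n-1$ and a linear map $\Phi\mapsto\Phi_\mu\in\mathcal S(\mathfrak h(V')\times V'\times\mathbf Q_v)$ such that, in the notation of (3.1),*
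$$O_\Phi(R)=O_{\Phi_\mu(\cdot,\cdot,a)}(R'),\qquad(U(t)\Phi)_\mu=U(t)\,L(t)\,u_{a^2/2}(t)\,\Phi_\mu.$$
*If $\Phi$ is basic and $\mu$ is a unit, then $\Phi_\mu$ is the product of the basic function and the characteristic function of $\mathbf Z_v$.*

*Proof.* (1) Suppose that $v$ is finite and $\Phi$ is basic. The integral is a sum of terms of absolute value 1, indexed by some of the lattices lying between two lattices of index $|\Delta|_v^{-1}$. There are at most $|\Delta|_v^{-n}$ of these. The general case at a finite place follows by scaling $X$ and $y$.

For $v=\infty$, choose $Y=(X,y)$ of minimal norm in its orbit. The element $g$ is determined by the two bases $(X^jy)$ and $(gX^jy)$. Cramer's rule gives $\|g\|\ll(1+\|gY\|)^{A'}|\Delta|^{-1/2}$. The coordinates of $R$ are also polynomially bounded in $\|gY\|$. The bound follows because a fixed negative power of $\|g\|$ is integrable on $U(V)$.

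For the other parts, note that a closed orbit of $U(V)$ in $\mathfrak h(V)$ or $V$ has a locally bounded Borel section. At infinity the section can be chosen of polynomial growth. Indeed, the least norm of an element carrying a base point to a given point is a locally bounded semialgebraic function on a closed set.

(2) Put $K=K_P$. The elements of $\mathfrak h(V)$ with characteristic polynomial $P$ form finitely many closed orbits. They correspond, by $X=\iota(x)$, to the conjugacy classes of embeddings $\iota:K\to\mathfrak h(V)$ which make $V$ free of rank one over $K\otimes E_v$.

Choose a generator $y_\iota$ of this module. Then $\langle\alpha y_\iota,\alpha y_\iota\rangle=\operatorname{tr}(c\alpha\bar\alpha)$ for some $c\in K^\times$, and the stabilizer of $\iota$ is $T_\iota=\{\alpha:\alpha\bar\alpha=1\}$. Let $\theta_K$ be the composite of $\theta$ with the norm to $E_v$. For $\phi\in\mathcal S(V)$, set
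$$w_\iota(\phi)(\xi)=|\xi|^{1/2}\int_{T_\iota}\phi(\beta\alpha y_\iota)\,\theta_K(\beta\alpha)\,d\beta\qquad\text{if }\xi=c\alpha\bar\alpha,$$
and set it equal to zero for other $\xi$.

This is the construction in [JL, §§1, 3–6] of the Kirillov model of the representation attached to $\theta_K$, which is $\Pi_K$. The map $w_\iota:\mathcal S(V)\to\Pi_K$ is continuous, and equivariant for the Weil representation of $\mathrm{SL}_2(K)$. It is surjective for finite $v$. For $v=\infty$ its image is dense in the space of vectors supported where $\xi/c$ is positive at all real places.

Unfolding the definition gives
$$W_{\Phi,P}=\sum_\iota\theta\big(\delta(\iota(x),y_\iota)\big)\int_{U(V)/T_\iota}\theta(\det g)\;w_\iota\big(\Phi(g\iota(x)g^{-1},g\,\cdot)\big)\,dg.\tag{3.2}$$
Using a section as above, the integral converges already in $\mathcal S(V)$. This proves the first two assertions. For surjectivity, take $\Phi$ supported very near $\iota(x)$ in the first variable. In the unramified case the lattices in (1) are fractional ideals of $\mathcal O_K$, and the sum is the usual formula for the spherical Whittaker function.

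(3) Choose $y_0$ with $\langle y_0,y_0\rangle=\mu$. Let $V'=y_0^\perp$, with the form $\mu^{-1}\langle\cdot,\cdot\rangle$. Given $X$, write $Xy_0=y'+ay_0$ with $y'\in V'$, and let $X'$ be the compression of $X$ to $V'$. This identifies $\mathfrak h(V)$ with $\mathfrak h(V')\times V'\times\mathbf Q_v$. Block matrix calculations give
$$R_{X,y_0}=\frac\mu{z-a-R_{X',y'}},\qquad\delta(X,y_0)=y_0\wedge\delta(X',y'),$$
$$\tfrac12\operatorname{tr}X^2=\tfrac12\operatorname{tr}X'^2+\langle y',y'\rangle_{V'}+\tfrac12a^2.$$
Let $y\mapsto g_y$ be a section over the quadric $\langle y,y\rangle=\mu$, which is $U(V)/U(V')$. Put
$$\Phi_\mu(X)=\int\Phi(g_yXg_y^{-1},y)\,\theta(\det g_y)\,dy.$$
This is a Schwartz function, and the first identity is Fubini's theorem. The second holds because conjugation preserves $\operatorname{tr}X^2$. In the unramified case $\mathrm{GL}_n(\mathbf Z_v)$ acts transitively on the integral points of the quadric, and we choose $g_y$ in this group for integral $y$. ∎

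### 3.3. The global sum

Fix Hermitian spaces $V_v$ of rank $n$ for $v\notin S$, with any signature at infinity. Let $\Phi=\bigotimes_{v\notin S}\Phi_v$, with almost all factors basic, and let $\varphi\in C_c^\infty(\mathcal B_n^\circ(\mathbf Q_S))$. Put $W_{\varphi,P}(\xi)=|\xi|_S^{1/2}\varphi(P,\xi)$, and define
$$\Theta(\varphi,\Phi)=\sum_{R\in\mathcal B_n^\circ(\mathbf Q)}\varphi(R)\prod_{v\notin S}O_{\Phi_v}(R)=\sum_P\ell(W_{\varphi,P}\otimes W_{\Phi,P}).\tag{3.3}$$
The second equality is the product formula.

The sum converges absolutely by Lemma 3.1(1). Indeed, the contributing $R$ lie in a lattice. On this lattice the non-zero rational numbers $\Delta(R)$ have bounded denominator and polynomial size.

For $t\in\mathbf Q$ we let $U(t)$ and $L(t)$ act at all places outside $S$.

**Lemma 3.2.** *Fix $\varphi$ and a liftable class $\mathcal K$. There is a neighbourhood $\mathfrak n$ of $0$ in $\mathbf Q_S$ with the following property. If $t\in\mathbf Q\cap\mathfrak n$ and every factor of $K_P$ lies in $\mathcal K$, then replacing $\Phi$ by $L(t)\Phi$ does not change the term indexed by $P$ in (3.3).*

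*Proof.* By Krasner's lemma and compactness, only finitely many pairs $(K_P\otimes\mathbf Q_S,W_{\varphi,P})$ occur up to isomorphism.

A compactly supported, locally constant function $W$ belongs to every Kirillov model. The local functional equation bounds the support of its Weyl translate in terms of the conductors of finitely many twists. So $n^-(t)$ fixes $W$ for small $t$, uniformly over representations of bounded conductor.

We may therefore regard $W_{\varphi,P}\otimes W_{\Phi,P}$ as a vector in the tensor product of the lifts, with $S$-component fixed by $n^-(t)$. On that representation $\ell$ is evaluation of a cusp form at the identity, so it is invariant under $\mathrm{GL}_2(K_P)$. Now apply Lemma 3.1(2). ∎

**Proposition 3.3.** *Suppose that the fields of degree less than $n$ form a liftable class. For each $\varphi$ there is a neighbourhood $\mathfrak n$ of $0$ in $\mathbf Q_S$ such that*
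$$\Theta(\varphi,U(t)\Phi)=\Theta(\varphi,\Phi)$$
*for all $t\in\mathbf Q\cap\mathfrak n$, all $(V_v)$ and all $\Phi$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. Fix $\mu\in\mathbf Q^\times$ represented by $V_\infty$; other values contribute nothing. Use (3.1) to write the restriction of $\varphi$ to $s_0=\mu$ as $\varphi_\mu(R',a)$. As $\mu$, $a$ and $R'$ vary, only finitely many functions $\varphi_\mu(\cdot,a)$ and $\varphi_\mu(R',\cdot)$ occur. The conditions on $t$ below are therefore uniform.

By Lemma 3.1(3), the terms of $\Theta(\varphi,U(t)\Phi)$ with $s_0=\mu$ contribute
$$\sum_{a\in\mathbf Q}\Theta\Big(\varphi_\mu(\cdot,a),\;U(t)L(t)\big(u_{a^2/2}(t)\Phi_\mu\big)(\cdot,\cdot,a)\Big).$$
For small $t$ we can remove $U(t)$ by induction, and then $L(t)$ by Lemma 3.2.

The remaining sum over $(R',a)$ converges absolutely, by the estimate used for (3.3). We sum first over $a$. For small $t$, the operator $u_{a^2/2}(t)$ at $S$ fixes $\varphi_\mu(R',\cdot)$. The inner sum is then the sum over $\mathbf Q$ of the adelic operator $u_{a^2/2}(t)$ applied to a Schwartz function on $\mathbf A$. Poisson summation removes this operator. Summing over $\mu$ completes the proof. ∎

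## 4. Crossing a wall at the real place

In this section $K_\infty=\mathbf C\times K'$ is an étale $\mathbf R$-algebra of degree $n$ with $r$ complex factors. Write $\Pi=\Pi_{K_\infty}=\Pi_{\mathbf C}\widehat\otimes\Pi_{K'}$. A generator $x$ of $K_\infty$ has a characteristic polynomial $P_x$, and it identifies $W_{\Phi,P_x}$ with a vector $W_{\Phi,x}\in\Pi$.

Let $\Omega\subset\mathfrak h(V)$ be the open set of elements having distinct eigenvalues and fewer than $r$ pairs of non-real eigenvalues. It is stable under multiplication by $\mathbf R^\times$.

Let $\mathfrak g=\mathfrak{sl}_2\times\mathfrak{sl}_2$ be the complexified Lie algebra of the distinguished factor $\mathrm{SL}_2(\mathbf C)$. Write $e,e^-$ for the upper and lower nilpotent generators of the holomorphic factor, and $\bar e,\bar e^-$ for those of the antiholomorphic factor. Let $C\in U(\mathfrak g)$ be the Casimir element of the subgroup $\mathrm{SL}_2(\mathbf R)$.

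**Proposition 4.1.** *Let $\nu$ be a continuous seminorm on $\Pi$. There are a non-zero polynomial $p$ and an integer $l$ with the following property. Let $D$ be a linear form on $\Pi$ bounded by a multiple of $\nu$, and let $t_0\in\mathbf R^\times$. Suppose that*
$$D(W_{U(t_0)\Phi,x})=0$$
*for all $V$, all $\Phi\in C_c^\infty(\Omega)\otimes\mathcal S(V)$, and a dense set of generators $x$. Then $D\circ p(C)(e+\bar e)^l=0$.*

*Proof.* **Step 1: reduction to rank two.** Fix $\phi\in\mathcal S(V)$, and define a tempered distribution on $\mathfrak h(V)$ by $T_x(\Psi)=D(W_{\Psi\otimes\phi,x})$. By (3.2), it is a sum of measures on the orbits of the elements $\iota(x)$. Their densities on $U(V)/T_\iota$ are $\theta(\det g)D(w_\iota(\phi\circ g))$, multiplied by continuous functions of $x$ of absolute value 1.

For bounded $x$, an embedding $\iota$ is recovered from $\iota(x)$ by polynomials with coefficients $O(|\operatorname{disc}P_x|^{-1})$. It follows that $T_x$ depends continuously on the generator $x$. It also follows that its total variation on a ball of radius $\varrho\ge1$ is
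$$O\big((\varrho/|\operatorname{disc}P_x|)^{A}\big)\tag{4.1}$$
for some $A$.

The operator $U(t_0)$ is convolution with a multiple of $\psi(\operatorname{tr}X^2/2t_0)$, and $\operatorname{tr}X^2$ is constant on the support of $T_x$. The hypothesis therefore says that the Fourier transform $\widehat T_x$ vanishes on $\Omega$. By continuity this holds for every generator $x$.

Take $V=V_1\perp V_2$, where $V_1$ has signature $(1,1)$ and $V_2$ carries any embedding of $K'$ of the type used in (3.2). Let $\mathfrak s$ be the trace zero part of $\mathfrak h(V_1)$, and put
$$\mathcal H=\{J\in\mathfrak s:J^2=-1\}.$$
This is a hyperboloid of one sheet, on which $SU(V_1)\cong\mathrm{SL}_2(\mathbf R)$ acts transitively. A base point $J_0\in\mathcal H$ extends the embedding of $K'$ to an embedding $\iota$ of $K_\infty$.

Choose an invertible generator $x'$ of $K'$, and put $x_\varepsilon=(i\varepsilon,x')$ and $X_0=\iota(0,x')$. The centralizer of $X_0$ in $\mathfrak h(V)$ is $\mathfrak s\oplus\mathfrak z$, where $\mathfrak z=\mathbf R\times K'$. Its orthogonal complement $\mathfrak q$ is the tangent space to the orbit of $X_0$.

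Near $X_0$, the elements with characteristic polynomial $P_{x_\varepsilon}$ are exactly those of the form $g_Z(\varepsilon J,x')g_Z^{-1}$. Here $J\in\mathcal H$ with $\varepsilon J$ small, and $Z\mapsto g_Z$ is a local section for the orbit of $X_0$, parametrized by small $Z\in\mathfrak q$. In these coordinates the invariant measure is a smooth density in $Z$ times $dJ$. Substituting $Z=\varepsilon Z'$, the rescaled point $(X-X_0)/\varepsilon$ has norm comparable to $\|J\|+\|Z'\|$ and tends to $J+Z'$.

Now evaluate $T_{x_\varepsilon}$ on $\Psi((X-X_0)/\varepsilon)$. By (4.1), the complement of a fixed neighbourhood of $X_0$ contributes less than any power of $\varepsilon$. On that neighbourhood we use dominated convergence. After multiplication by suitable non-zero constants, the rescaled distributions converge to
$$F(J)\,dJ\ \otimes\ \delta_{\mathfrak z}\ \otimes\ dZ',\qquad F(gJ_0g^{-1})=D(w_\iota(\phi\circ g))\quad(g\in SU(V_1)),$$
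where $\delta_{\mathfrak z}$ is the Dirac measure at $0\in\mathfrak z$.

The Fourier transform of the limit is a multiple of $\widehat{F\,dJ}\otimes1\otimes\delta_{\mathfrak q}$, and it still vanishes on $\Omega$. If $Y\in\mathfrak s$ has distinct real eigenvalues, then $Y+z\in\Omega$ for generic $z\in\mathfrak z$. Thus $\widehat{F\,dJ}$ vanishes near every such $Y$.

**Step 2: vectors fixed by a circle.** Take $\phi=\phi_1\otimes\phi_2$ with $\phi_2$ fixed, and put $D_1(\phi_1)=D(w_\iota(\phi_1\otimes\phi_2))$. This is a tempered distribution on $V_1$ whose order is bounded in terms of $\nu$. Hence $|F(J)|\ll\|J\|^{l_0}$, with $l_0$ depending only on $\nu$.

Let $H$ be a maximal compact subgroup of $SU(V_1)$. It is the stabilizer of some $Y$ as above. If $\phi_1$ is $H$-invariant, then $F$ is a function of the height $h=\operatorname{tr}(JY)$. Moreover $\|J\|\ll1+|h|$, and $dJ$ pushes forward to a multiple of $dh$.

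Test $F\,dJ$ against $\alpha(h)\beta(\varepsilon J^\perp)$, where $J^\perp$ is the component of $J$ orthogonal to $Y$. Here $\hat\alpha\in C_c^\infty(\mathbf R^\times)$, $\hat\beta$ is smooth with compact support, and $\beta(0)=1$. The result is zero for small $\varepsilon$. Letting $\varepsilon\to0$, we find that the one-variable Fourier transform of $F$ is supported at $0$. So $F$ is a polynomial in $h$ of degree at most $l_0$.

Let $C_1$ be the Casimir operator of $SU(V_1)$. A non-zero polynomial $p_1(C_1)$, depending only on $l_0$, kills all polynomials on $\mathcal H$ of degree at most $l_0$. Thus $D_2=D_1\circ p_1(C_1)$ kills every test function fixed by some maximal compact subgroup of $SU(V_1)$.

**Step 3: the differential equation.** Identify $V_1$ with $M_2(\mathbf R)$ so that $SU(V_1)$ acts by left multiplication, the scalars $U(1)$ act by right multiplication through $SO(2)$, and $\langle y,y\rangle$ is a multiple of $\det y$. The left and right Casimir operators agree. In the Weil representation, $C$ acts as a non-constant affine function of them; this is the Casimir identity for the dual pair $(\mathrm{SL}_2,O(2,2))$ [HT].

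By the definition of $w_\iota$, the distribution $D_2$ has right weight $\pm2(k-1)$. Label the right raising and lowering operators $\partial,\partial'$ so that $D_2\circ\partial^{k-1}$ has right weight 0. This distribution still kills the test functions of Step 2.

The space $\mathrm{GL}_2(\mathbf R)/SO(2)$ is the product of the hyperbolic plane with $\mathbf R^\times$. On it, the test functions which are radial about some point of the plane span a dense subspace, as one sees by convolving with a radial approximate identity. So $D_2\circ\partial^{k-1}$ vanishes where $\det y\ne0$.

On the relevant weight space, $\partial^{k-1}\partial'^{\,k-1}$ is a polynomial of degree $k-1$ in the Casimir operator. Hence $D_1\circ p(C)$ is supported on $\det y=0$, for a non-zero polynomial $p$ depending only on $\nu$ and $k$. Its order is bounded, so it is killed by a fixed power of $\det y$.

Multiplication by $\det y$ is a multiple of the action of $e+\bar e$. As $V_2$, its embedding and $\phi_1\otimes\phi_2$ vary, the vectors $w_\iota(\phi_1\otimes\phi_2)$ span a dense subspace of $\Pi$. The proposition follows. ∎

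## 5. Existence of base change

**Proposition 5.1.** *For each $n$, the number fields of degree at most $n$ form a liftable class.*

We argue by induction on $n$, and then on the number $r$ of complex places. The case $r=0$ is [CNT, Theorem 1.1]. Let $K$ have degree $n$ and $r\ge1$ complex places, and fix one such place $w$. We use the notation of §4 with $\mathbf C=K_w$.

There are only finitely many possibilities for $K_S=K\otimes\mathbf Q_S$. The choices at $S$ in the next paragraph depend only on this algebra.

Choose $x_0,\xi_0\in K_S$ with $(P_{x_0},\xi_0)\in\mathcal B_n^\circ(\mathbf Q_S)$. Then $\operatorname{tr}\xi_0$ is invertible. Put $\zeta(b)=\psi_S(-\operatorname{tr}b\xi_0)$, and choose $b_0\in\mathbf Q$ with $\zeta(b_0)\ne1$. Choose an open ideal $\mathfrak m$ in the radical of $\mathcal O_{K_S}$ and a compact open neighbourhood $\mathcal U$ of $x_0$, small enough that the following conditions hold:

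- The central character of $\Pi_K$ is trivial on $1+\mathfrak m$.
- The element $b_0$ lies in $\mathfrak b=\{b\in K_S:\zeta(b\mathfrak m)=1\}$.
- The map $x\mapsto P_x$ is injective on $\mathcal U$, and $(P_x,\xi)\in\mathcal B_n^\circ(\mathbf Q_S)$ for $x\in\mathcal U$ and $\xi\in\xi_0(1+\mathfrak m)$.

Let $W_S$ be the characteristic function of $\xi_0(1+\mathfrak m)$. Define $\varphi$ by $W_{\varphi,P_x}=W_S$ for $x\in\mathcal U$, and $W_{\varphi,P}=0$ for all other $P$.

Define linear forms on $\Pi_K^S$ by
$$\lambda(W)=\ell(W_S\otimes W),\qquad D_a=\lambda\circ n^-(a)-\lambda\quad(a\in K).$$
Here $\mathrm{GL}_2(K)$ acts at the places outside $S$. For $u,u'\in K\cap(1+\mathfrak m)$ and $b\in K\cap\mathfrak b$, we have
$$\lambda\circ\begin{pmatrix}u&b\\0&u'\end{pmatrix}=\zeta(b)\lambda.\tag{5.1}$$

Choose an open ideal $\mathfrak n\subset\prod_{p\in S}\mathbf Z_p$ with $\mathfrak n\mathfrak b\subset\mathfrak m$. We take it small enough for Proposition 3.3, and for Lemma 3.2 applied to the fields already treated. It too depends on $K$ only through $K_S$ and $r$. We will show that $D_t=0$ for $t\in\mathbf Q\cap\mathfrak n$.

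**Lemma 5.2.** *Let $a=tu$, with $t\in\mathbf Q^\times\cap\mathfrak n$ and $u\in K\cap(1+\mathfrak m)$. Put $\bar e_a=\operatorname{Ad}(n^-(-a))\bar e$. Then $D_a\circ\bar e_a^{\,l}e^l=0$ for some $l$.*

*Proof.* Since $D_{tu}=D_t\circ\operatorname{diag}(u,1)$, we may assume that $a=t$.

Fix $t_0\in\mathbf Q^\times\cap\mathfrak n$, and suppose that $\Phi_\infty\in C_c^\infty(\Omega)\otimes\mathcal S(V)$. Then only fields already treated occur in $\Theta(\varphi,\Phi)$ and $\Theta(\varphi,L(t)\Phi)$. Proposition 3.3 and Lemma 3.2 give
$$\Theta(\varphi,L(t)U(t_0)\Phi)=\Theta(\varphi,L(t)\Phi)=\Theta(\varphi,\Phi)=\Theta(\varphi,U(t_0)\Phi).$$

The finite components of $U(t_0)\Phi$ are arbitrary. Given $x\in K\cap\mathcal U$, multiply one of them by the characteristic function of the set of $X$ whose characteristic polynomial lies in a small neighbourhood of $P_x$. Let this neighbourhood shrink. By absolute convergence, only the term indexed by $P_x$ survives. Using Lemma 3.1(2), we obtain
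$$D_t(W_{U(t_0)\Phi_\infty,x}\otimes W_{\rm fin})=0$$
for every $W_{\rm fin}$.

The set $K\cap\mathcal U$ is dense in $K_\infty$. By (2.1) and Proposition 4.1, we have $D_t\circ Z_0=0$ for an element $Z_0=p(C)(e+\bar e)^l$.

For $b\in K\cap\mathfrak b$ and $u=1+bt$, put $\tau_b=n(-1/t)\operatorname{diag}(u,1)\,n(1/t)$. Then
$$\tau_b=\begin{pmatrix}u&b\\0&1\end{pmatrix},\qquad n^-(t)\tau_b=\begin{pmatrix}1&b\\0&u\end{pmatrix}n^-(t).$$
So $D_t\circ\tau_b=\zeta(b)D_t$, by (5.1). The elements $u$ are dense in $K_w^\times$. Hence the subspace $\{Z\in U(\mathfrak g):D_t\circ Z=0\}$ is stable under the torus $n(-1/t)\operatorname{diag}(\mathbf C^\times,1)\,n(1/t)$.

The element $Z_0$ commutes with the real matrix $n(1/t)$. Under $\operatorname{diag}(S^1,1)$, the elements $e,\bar e^-$ have weight 1 and $\bar e,e^-$ have weight $-1$. The component of $C$ of highest weight is a non-zero multiple of $e\bar e^-$. So that of $Z_0$ is a non-zero multiple of $e^{l+\deg p}(\bar e^-)^{\deg p}$.

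Conjugation by $n(-1/t)$ fixes $e$ and takes $\bar e^-$ to a multiple of $\bar e_t$. Since $e$ and $\bar e_t$ commute, the lemma follows on increasing $l$. ∎

Realize the principal series $\Pi_{\mathbf C}$ on smooth sections of a line bundle over $\mathbf P^1(\mathbf C)$. The operator $\bar e_a^{\,l}e^l$ is elliptic away from $[1:0]$ and $[1:-a]$. Thus, for any fixed vector at the other places, the distribution $D_a$ of Lemma 5.2 is smooth away from these two points.

**Lemma 5.3.** *Let $t\in\mathbf Q^\times\cap\mathfrak n$, $Z\in U(\mathfrak g)$ and $e'\in\{e,\bar e\}$. If $D_t\circ Ze'^{\,l}=0$ for some $l$, then $D_t\circ Z=0$.*

*Proof.* Multiplication by a Schwartz function $H$ on $K_\infty$ acts on the Kirillov model as an integral of the operators $n(y)$ against the Fourier transform of $H$. Since $\operatorname{Ad}(n(y))Z$ is polynomial in $y$, we have a finite sum
$$H\cdot Z=\sum_jZ_j\cdot H_j,\tag{5.2}$$
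where $Z_j\in U(\mathfrak g)$ and the $H_j$ are derivatives of $H$. In particular, $Z$ preserves supports in $K_\infty$. Vectors of bounded support are dense. So it suffices to show that $D_t(ZW)=0$ for $W=W_\infty\otimes W_{\rm fin}$, with $W_\infty$ of bounded support.

Choose $h\in C_c^\infty(\mathbf C)$ equal to 1 near 0, and put $h_\varrho(\xi)=h(\varrho\xi_w)$. The operator $e'$ is a multiple of multiplication by $\xi_w$ or $\bar\xi_w$. The quotient of $1-h_\varrho$ by the $l$th power of this function is a smooth symbol. Its Fourier transform is the sum of a compactly supported distribution and a Schwartz function, so it acts on smooth vectors. Hence $(1-h_\varrho)W$ lies in the image of $e'^{\,l}$, and
$$D_t(ZW)=D_t(Zh_\varrho W)\qquad\text{for all }\varrho>0.$$

By strong approximation, choose $b\in K\cap b_0(1+\mathfrak m)$ such that $n(b)$ fixes $W_{\rm fin}$ and $b$ is very small at the infinite places other than $w$. Then $\zeta(b)=\zeta(b_0)\ne1$, while $\psi_\infty(\operatorname{tr}b\xi)$ is close to 1 on the support of $h_\varrho W_\infty$ for all large $\varrho$. So there is a single $H\in C_c^\infty(K_\infty)$ such that
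$$H(\xi)\big(\psi_\infty(\operatorname{tr}b\xi)-\zeta(b)\big)=\zeta(b)$$
on all these supports.

Put $u=1+bt$ and $a=t/u-t=-bt^2/u$. We have
$$n^-(t)n(b)=\begin{pmatrix}u^{-1}&b\\0&u\end{pmatrix}n^-(t/u).$$
Together with (5.1), this gives
$$D_t\circ(n(b)-\zeta(b))=\zeta(b)D',\qquad D'=D_a\circ n^-(t).$$
Since $a\in-b_0t^2(1+\mathfrak m)$ and $b_0t^2\in\mathfrak n$, Lemma 5.2 applies to $D_a$. So $D'$ is smooth away from $[1:-t]$ and $[1:-t/u]$. In particular, it is smooth near $[1:0]$. For large $\varrho$, (5.2) now gives
$$D_t(ZW)=D'(HZh_\varrho W)=\sum_j(D'\circ Z_j)(h_\varrho H_jW).\tag{5.3}$$

We claim that each term tends to 0 as $\varrho\to\infty$. On the chart $\mathbf C=\mathbf P^1(\mathbf C)-\{[1:0]\}$, vectors of $\Pi_{\mathbf C}$ are square-integrable functions, and $h_\varrho$ acts by convolution with $\varrho^{-2}\hat h(\cdot/\varrho)$. So for $W_w\in\Pi_{\mathbf C}$, the function $h_\varrho W_w$ tends to 0 in $L^2$, by Plancherel's theorem. It also tends to 0 uniformly with all its derivatives, by the Cauchy–Schwarz inequality.

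For a fixed vector at the other places, $D'\circ Z_j$ is the sum of a compactly supported distribution on this chart and a square-integrable function. This proves the claim on pure tensors. The Banach–Steinhaus theorem for bilinear forms on Fréchet spaces extends it to the completed tensor product. Thus (5.3) is zero. ∎

*End of the proof of Proposition 5.1.* Lemmas 5.2 and 5.3 give $D_t\circ\bar e_t^{\,l}=0$. Since $D_t\circ n^-(-t)=-D_{-t}$, this says that $D_{-t}\circ\bar e^{\,l}=0$. A second application of Lemma 5.3 gives $D_{-t}=0$.

So $\lambda$ is invariant under $n^-(t)$ for $t\in\mathbf Q\cap\mathfrak n$. Conjugating by diagonal matrices, it is invariant under $n^-(a)$ for all $a\in K\cap\mathfrak n\mathfrak m$. By (5.1) and the Iwahori factorization, it is invariant under $\mathrm{GL}_2(K)\cap U_S$. Here $U_S\subset\mathrm{GL}_2(K_S)$ is a principal congruence subgroup depending only on $\mathfrak m$, $\mathfrak n$ and $\mathfrak b$.

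By weak approximation, $\mathrm{GL}_2(K_S)=\mathrm{GL}_2(K)U_S$. The functions $g\mapsto\lambda(gW)$ therefore extend to $\mathrm{GL}_2(K)\backslash\mathrm{GL}_2(\mathbf A_K)/U_S$. They have moderate growth by (2.1), and they are not all zero. So there is an irreducible automorphic representation $\pi_K$ which agrees with $\Pi_K$ outside $S$ and has a non-zero $U_S$-fixed vector.

If $\pi_K$ were not cuspidal, it would be a constituent of the representation induced from two Hecke characters [La]. The infinitesimal character shows that these become algebraic after twisting by $|\cdot|^{(k-1)/2}$. The $p$-adic representation of $f$ would then be reducible on $G_K$, which is impossible because $f$ has no CM [Ri]. So $\pi_K$ is a lift, and its conductor is bounded in terms of $U_S$. ∎

*Proof of Theorem 1.4.* It remains to compare the local factors above $S$. By Proposition 5.1 and Brauer's theorem, $L(s,\pi\otimes\rho)$ is meromorphic for every $\rho\in\operatorname{Rep}(\mathbf Q)$. For a large finite set of places $T$, put
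$$c(\rho)=\frac{L^T(s,\pi\otimes\rho)}{L^T(1-s,\pi^\vee\otimes\rho^\vee)\prod_{v\in T}\gamma(s,\operatorname{rec}(\pi_v)\otimes\rho_v,\psi_v)}.$$
This meromorphic function is independent of $T$ and multiplicative in $\rho$. The functional equation of $\pi_K\otimes\chi$ and the inductivity of global constants give
$$c(\operatorname{Ind}_K^{\mathbf Q}\chi)=\prod_{w\mid S}\frac{\gamma(s,\pi_{K,w}\otimes\chi_w)}{\gamma(s,\Pi_{K,w}\otimes\chi_w)}.$$
So $c$ is trivial on $I_S(\mathbf Q)$. By [CNT], it is also trivial on inductions of characters of totally real fields.

Given $(K,\chi)$, Krasner's lemma and weak approximation provide a totally real field $F$ with $F_S\cong K_S$. The Grunwald–Wang theorem provides a character of $G_F$ with the same components as $\chi$ above $S$. The two induced representations agree on the decomposition groups above $S$. By Lemma 2.2, $c(\operatorname{Ind}\chi)$ is a constant root of unity.

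Fix $w\mid S$ and $\chi_w$, and take $\chi$ highly ramified at the other places above $S$. The central characters of $\pi_K$ and $\Pi_K$ agree, so the other factors in the product are 1 by stability. The two $\gamma$-factors at $w$ are therefore proportional.

Both local representations are unitary and generic, so their $L$-factors are determined by the zeros of their $\gamma$-factors in $\operatorname{Re}s<1/2$. Hence the $L$-factors agree. In particular, the representations themselves agree if $\pi$ is unramified below $w$. ∎

## 6. Proof of the main theorems

We use the following rationality theorem. The case $j=1$ is due to Hida [Hi], and the general case to Raghuram [Ra] and Li, Liu and Sun [LLS].

**Theorem 6.1.** *Let $K$ be any number field. Let $\Pi,\Sigma$ be regular algebraic cuspidal representations of $\mathrm{GL}_{j+1}(\mathbf A_K)$ and $\mathrm{GL}_j(\mathbf A_K)$ whose coefficient systems are balanced, i.e. satisfy the interlacing condition up to twist. There are non-zero periods $\Omega(\Pi,\Sigma,\varepsilon)$, indexed by signs $\varepsilon$ at the real places, with the following property. For each critical point $\frac12+m$ and each character $\chi$ of finite order, the number*
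$$\frac{L(\frac12+m,\Pi\times\Sigma\otimes\chi)}{\big((2\pi i)^{m[K:\mathbf Q]}\,g(\chi)\big)^{j(j+1)/2}\,\Omega(\Pi,\Sigma,\varepsilon)},\qquad\varepsilon_w=(-1)^m\chi_w(-1),$$
*is equivariant under the action of $\operatorname{Aut}(\mathbf C)$ on $(\Pi,\Sigma,\chi)$.*

The action of $\operatorname{Aut}(\mathbf C)$ on the Gauss sum $g(\chi)$ is governed by $\chi|_{\mathbf A_{\mathbf Q}^\times}=\det\operatorname{Ind}(\chi-1)$. We may therefore replace $g(\chi)$ by $g(\det\operatorname{Ind}\chi)$, absorbing a factor depending only on $K$ into the period. For Dirichlet characters, $g(\eta\eta')/g(\eta)g(\eta')$ is equivariant. Finally, strong multiplicity one shows that the formation of $\pi_K$, in its algebraic normalization, commutes with $f\mapsto f^\sigma$.

Fix $\sigma\in\operatorname{Aut}(\mathbf C)$. If $\rho=\operatorname{Ind}_K^{\mathbf Q}\chi$, the exponent of $u^\pm(f)$ in the denominator of $A(m,f,\rho)$ is $r_2(K)+\#\{w:\varepsilon_w=\pm1\}$. This depends only on $K$ and $\varepsilon$. So Theorems 1.4 and 6.1 give constants $\kappa(K,\varepsilon)\in\mathbf C^\times$ such that
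$$\sigma\big(A(m,f,\operatorname{Ind}\chi)\big)=\kappa(K,\varepsilon)\,A(m,f^\sigma,\operatorname{Ind}\chi^\sigma)\tag{6.1}$$
for all $1\le m\le k-1$ and all $\chi$ with $(-1)^m\chi_w(-1)=\varepsilon_w$.

*Proof of Theorem 1.1.* Meromorphic continuation was proved in §5. Suppose that $m\ne k/2$. The entire function $L(s,f\otimes\operatorname{Ind}\chi)$ is non-zero at $m$. For $m\ge(k+1)/2$ this follows from the Euler product and non-vanishing on the edge of the critical strip [Sha]. For $m\le(k-1)/2$ it then follows from the functional equation, since the gamma factors are finite at critical points.

By Brauer's theorem, $A(m,f,\rho)$ is finite and non-zero for every $\rho\in\operatorname{Rep}(\mathbf Q)$. We obtain a homomorphism
$$\kappa_m:\operatorname{Rep}(\mathbf Q)\to\mathbf C^\times,\qquad\kappa_m(\rho)=\frac{\sigma(A(m,f,\rho))}{A(m,f^\sigma,\rho^\sigma)}.$$
It is trivial on $I_\infty(\mathbf Q)$ by (6.1), and on Dirichlet characters by Shimura's theorem. If $\eta$ is an odd Dirichlet character, then $\rho-d^+\cdot1-d^-\cdot\eta$ lies in $I_\infty(\mathbf Q)$ by Lemma 2.1. So $\kappa_m=1$, which is the theorem for $m\neq k/2$.

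Since $k\ge3$, the point $m=k-1$ is not central. Every system of signs is attained by a character, so we deduce that $\kappa(K,\varepsilon)=1$ for all $K$ and $\varepsilon$. Now (6.1) gives the theorem at $m=k/2$ for monomial representations, and hence for their sums. ∎

*Proof of Theorem 1.2.* Let $f$ be the newform attached to $E$ by the modularity theorem, and put $G=\operatorname{Gal}(M/\mathbf Q)$. The function $L(E/M,s)$ is entire by Theorem 1.4. The quotient in the statement is a rational multiple of $A(1,f,\operatorname{Ind}_M^{\mathbf Q}1)$. We may assume that it is non-zero.

If $H\subset G$ is nilpotent, then
$$L(E/M,s)=\prod_\tau L(s,f\otimes\operatorname{Ind}_H^G\tau)^{\dim\tau},$$
where $\tau$ runs over the irreducible representations of $H$. Each $\tau$ is monomial, so each factor is entire, and hence non-zero at 1. By Brauer's theorem, the homomorphism $\kappa_1$ is defined on all virtual representations of $G$.

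Let $F=\mathbf Q$ if $M$ is totally real, and otherwise let $F\subset M$ be an imaginary abelian field. By [D73, Proposition 1.5], $\operatorname{Ind}_M^F1-[M:F]$ is an integral combination of elements $\operatorname{Ind}_K^F(\chi-1)$, where $F\subset K\subset M$ and $\chi$ is a character of $\operatorname{Gal}(M/K)$. All such $\chi$ are totally even. Thus (6.1) gives
$$\kappa_1(\operatorname{Ind}_M^{\mathbf Q}1)=\kappa_1(\operatorname{Ind}_F^{\mathbf Q}1)^{[M:F]}.$$
The right side is 1, because $\operatorname{Ind}_F^{\mathbf Q}1$ is a sum of Dirichlet characters. ∎

*Proof of Theorem 1.3.* The representation $\pi_K$ is not dihedral, since the Galois representation of $f$ stays irreducible on open subgroups. It is not of tetrahedral or octahedral type, since its weight is regular. So $\operatorname{Sym}^i\pi_K$ exists and is cuspidal for $i\le4$ [GJ, KS, Ki]. The pairs $(\operatorname{Sym}^j\pi_K,\operatorname{Sym}^{j-1}\pi_K)$ are balanced, and
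$$\operatorname{Sym}^j\otimes\operatorname{Sym}^{j-1}=\bigoplus_{i=1}^j\operatorname{Sym}^{2i-1}\otimes{\det}^{\,j-i}.$$

The points in question have real part at least 1 in the unitary normalization. There the Rankin–Selberg $L$-functions are finite and non-zero [Sha]. Individual Euler factors are finite, non-zero and equivariant, so we may ignore finitely many of them.

Put
$$B_i(f,\rho)=\frac{L(m-(j-i)(k-1),\operatorname{Sym}^{2i-1}f\otimes\rho)}{g(\det\rho)^i}.$$
Brauer's theorem and induction on $i$ show that these numbers are finite and non-zero. So $\beta_i(\rho)=\sigma(B_i(f,\rho))/B_i(f^\sigma,\rho^\sigma)$ defines a homomorphism on $\operatorname{Rep}(\mathbf Q)$.

Let $\omega$ be the nebentypus of $f$. Since $\sum_{i\le j}i=j(j+1)/2$, Theorem 6.1 shows that $\rho\mapsto\prod_{i\le j}\beta_i(\rho\otimes\omega^{j-i})$ is trivial on $I_\infty(\mathbf Q)$. As $I_\infty(\mathbf Q)$ is an ideal, induction on $j$ shows that $\beta_j$ is trivial on it. We conclude by applying Lemma 2.1 to $\rho-d^+\cdot1-d^-\cdot\eta$. ∎
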